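# The analytic Langlands correspondence for $\mathrm{PGL}_n$ with wild ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** The analytic Langlands correspondence of Etingof, Frenkel and Kazhdan predicts that the joint spectrum of Hecke operators on $L^2(\mathrm{Bun}_G)$, for a complex curve, is a set of opers satisfying a reality condition. Klyuev and Wang constructed wildly ramified Hecke operators for $\mathrm{PGL}_2$ on $\mathbb P^1$, and left open the multiplicities and the description of the spectrum. In this paper we prove the correspondence for $\mathrm{PGL}_n$ on a hyperbolic punctured curve of any genus, with generic ramification of any depth. The Hecke operators are compact, their joint spectrum is simple, and the opers that occur are exactly those of the prescribed irregular type whose monodromy and Stokes data are real.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Hecke operators. 4. Separation of variables. 5. The differential equation.

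## 1. Introduction

### 1.1. Analytic Langlands correspondence

Let $X$ be a smooth projective connected curve over $\mathbb C$, let $S\subset X$ be a finite set, and let $G$ be a reductive group. Etingof, Frenkel and Kazhdan [EFK1–EFK4], building in part on [Te], consider Hecke operators acting on square-integrable half-densities on the moduli space of $G$-bundles with Borel reductions at $S$. They conjecture that these operators are compact, normal and commuting. The joint spectrum should be parametrized by the opers for the dual group that have regular singularities at $S$ and real monodromy.

Most known results concern $\mathrm{PGL}_2$ with tame ramification. For $X=\mathbb P^1$, the paper [EFK3] proves compactness, simplicity of the spectrum and reality of the opers. It also shows that all real opers occur when $|S|$ is 4 or 5. Ambrosino and Teschner [AT] obtain this last statement for any number of points, with nonzero twisting parameters. Compactness is proved in genus one in [Kl] and in every genus in [Po]. In higher rank, Dimakis and Wentworth [DW] prove that real opers on a compact curve are discrete.

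The wildly ramified case was proposed in [EFK4, §2.14] and studied by Klyuev and Wang [KW] for $\mathrm{PGL}_2$ on $\mathbb P^1$. They replace $S$ by a non-reduced divisor and prove that the resulting Hecke operators are compact. They also show that the eigenvalues satisfy oper equations with irregular singularities. They expect the eigenspaces to be one-dimensional, and the spectrum to be cut out by a condition on Stokes data.

### 1.2. Summary of the paper

We prove both expectations, in every rank and genus.

Let $X$ have genus $g$ and canonical bundle $K$. Let $D=\sum r_p\,p$ be an effective divisor with support $S$. Put $X^\circ=X\setminus S$, $\Omega=K(D)$ and $w=\deg\Omega$. We assume
$$2g-2+|S|>0,\qquad \deg D\ge2,\qquad w\ge 2. \tag{1.1}$$
If $D$ is not reduced, the last two conditions follow from the first.

Fix $n\ge2$ and unitary characters $\chi_1,\dots,\chi_n$ of $\mathcal O_D^\times$ with trivial product. Near $p\in S$ we write $r=r_p$, and $y,z$ denote two copies of a coordinate centered at $p$. Put
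$$\gamma_b(y)=\partial_y\log\chi_b(z-y),\qquad z-y\in(\mathbb C[z]/z^r)^\times .$$
This is a polynomial in $y^{-1}$ of degree at most $r$. We assume that $\chi$ is *generic*: when $r\geq2$, the coefficients of $y^{-r}$ in $\gamma_1,\dots,\gamma_n$ are distinct. There is no condition when $r=1$.

On the automorphic side, $\mathcal H$ is the space of $\chi$-twisted square-integrable half-densities on the stack of $\mathrm{PGL}_n$-bundles with a Borel reduction along $D$. It carries Hecke operators $H_y$, $y\in X^\circ$, defined in §2.2. For $n=2$ and $g=0$ this includes the setting of [KW].

On the spectral side, fix $\kappa=K^{(n-1)/2}$ and write $\delta=y^r\partial_y$ near $p$. Let $\mathrm{Op}_\chi$ be the set of holomorphic operators $L=\partial^n+a_2\partial^{n-2}+\dots+a_n:\kappa^{-1}\to K\kappa$ on $X^\circ$ such that, at each $p\in S$,
$$y^{rn}L\equiv\prod_{b=1}^n\Big(\delta-y^r\gamma_b-\tfrac{r(n-1)}2\,y^{r-1}\Big)\mod y^r\,\mathbb C\{y\}[\delta]. \tag{1.2}$$
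We call $L$ *real* if its local system of solutions has an antilinear automorphism preserving the growth filtrations at $S$. For $r\ge2$ these are the Stokes filtrations, given by exponential growth along generic rays. For $r=1$ we filter by power growth and ignore logarithms. The condition at such a point is automatic unless two exponents differ by a nonzero integer.

**Theorem 1.1.** *Assume (1.1), and let $\chi$ be generic.*

*(a) The operators $H_y$ on $\mathcal H$ are compact, normal and mutually commuting, and their common kernel is zero.*

*(b) $\mathcal H$ is the orthogonal sum of the joint eigenspaces, and each of these is one-dimensional.*

*(c) Each joint eigenvalue $\beta(y)$ satisfies $L\beta=0$ and $L^t\bar\beta=0$ for a unique $L\in\mathrm{Op}_\chi$. This $L$ is real.*

*(d) Every real $L\in\mathrm{Op}_\chi$ arises from exactly $n$ eigenvalues. They are the single-valued solutions of these two equations for which $y^{-r(n-1)}\beta$ is square-integrable near $S$ and $\det(\partial^i\bar\partial^j\beta)_{0\le i,j<n}=c$. The constant $c\ne0$ does not depend on $L$.*

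Thus the $L^2$ space of each of the $n$ components of the moduli stack has an orthogonal basis indexed by real opers.

In Section 3 we prove (a). As in [EFK3, KW, Kl, Po], compactness comes from the dominance of a power of the Hecke correspondence.

In Section 4 we construct a unitary map $U$ from a component of the automorphic space for $\mathrm{GL}_n$ onto an exterior power of $L^2(X)$. It is an $L^2$ version of the chain of Fourier transforms of Drinfeld [Dr] and Laumon [La]. The link between that chain and Sklyanin's separation of variables goes back to [Fr]; see [GS] for the classical picture.

In Section 5 we show that $U$ turns Hecke eigenfunctions into Slater determinants attached to real opers. The determinants of distinct real opers are orthogonal, so every real oper must occur. Determinants of this kind appear in [ER]. The orthogonality argument is modelled on [CGL] and is related to the positivity used in [DW].

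We do not treat non-generic or twisted irregular types, or $\mathbb P^1$ with $|S|\le2$.

## 2. Preliminaries

We often omit tensor signs between line bundles. The bundle $|\mathcal L|$ has as transition functions the absolute values of those of $\mathcal L$. Thus half-densities on $Z$ are sections of $|K_Z|$. The letter $c$ denotes various constants.

### 2.1. Bundles with flags along a non-reduced divisor

Let $\mathfrak B_k$ be the stack of rank $k$ bundles $E$ with a full flag $F_1\subset\dots\subset F_k=E|_D$ of $\mathcal O_D$-direct summands. Let $\mathfrak B_k^{\rm red}$ be the same stack for the reduced divisor $S$. Both are smooth. Their components are indexed by the degree and carry only constant regular functions.

Let $E\in\mathfrak B_k^{\rm red}$, and let $A\subset E$ be a proper nonzero subbundle with quotient $B$. Give $A$ and $B$ the induced flags. Write $h(A,B)=h^1-h^0$ for the sheaf of flag-preserving maps $A\to B$. By Riemann–Roch,
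$$h(A,B)+h(B,A)=\operatorname{rk}A\cdot\operatorname{rk}B\cdot(2g-2+|S|)>0. \tag{2.1}$$
Stability for equally spaced parabolic weights means that $h(A,B)<h(B,A)$ for all $A$. The bundles having a subbundle of a given numerical type have codimension at least $h(A,B)$. So a general point is stable and has only scalar automorphisms.

By the *generic locus* of $\mathfrak B_k$ or $\mathfrak B_k^{\rm red}$ we mean a sufficiently small dense open substack. It is a $\mathbb G_m$-gerbe over a smooth variety, and all $L^2$ spaces are taken there.

We use the following standard *uniformization* property. Two bundles of the same rank with identified determinants are isomorphic over $X\setminus x$, compatibly with the determinants. Subject to this compatibility, the isomorphism may be prescribed on any finite subscheme of $X\setminus x$.

Put $\lambda(E)=\det R\Gamma(X,E)$ and $\nu_b=\det_{\mathbb C}(F_b/F_{b-1})$. With Deligne's pairing [De], we have up to constant lines
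$$\lambda(E\otimes E')=\lambda(E)^{\operatorname{rk}E'}\lambda(E')^{\operatorname{rk}E}\langle\det E,\det E'\rangle,\qquad \langle\det E,\mathcal O(D)\rangle=\textstyle\prod\nu_b .$$
Together with Serre duality this gives
$$K_{\mathfrak B_k}=\Theta^2\,\langle\det E,K\rangle^{k-1}\prod_b\nu_b^{k+1-2b},\qquad \Theta=\lambda(E)^k\lambda(\det E)^{-1}. \tag{2.2}$$

We also write $\chi_b$ for a unitary line bundle on $\mathfrak B_k$. Its sections are functions of a generator $f_b$ of $F_b/F_{b-1}$ that are multiplied by $\chi_b(t)$ when $f_b$ is replaced by $tf_b$.

### 2.2. Definition of the Hecke operators

Consider pairs $E^-\subset E$ such that $\ell=E/E^-$ has length one and is supported at $y$. For fixed $E^-$ and $y$, the bundles $E$ form a projective space $\mathbb P^{k-1}$. Let $\omega$ be its canonical bundle. For any line bundle $\mathcal N$ on $X$,
$$\omega=\ell^k(\det E)_y^{-1}K_y^{k-1},\qquad\lambda(E\otimes\mathcal N)=\lambda(E^-\otimes\mathcal N)\,\ell\,\mathcal N_y. \tag{2.3}$$

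The Beilinson–Drinfeld isomorphism (see [EFK2]) is
$$K_{\mathfrak B_k}(E)\cong K_{\mathfrak B_k}(E^-)\,\omega^2K_y^{1-k}.$$
It is local at $y$, and it is pulled back from the stack without flags, where $y$ ranges over all of $X$. On each component there it is unique up to a constant. So up to a constant it agrees with the isomorphism given by (2.2) and (2.3). For $y\in X^\circ$ and a twisted half-density $\psi$, put
$$(H_y\psi)(E^-)=\int_{E\supset E^-}\psi(E).$$
For $k=n$ this depends on $y$ as a section of $|K|^{1-n}=\kappa^{-1}\bar\kappa^{-1}$.

Let $\widetilde{\mathcal H}^d$ be the space of $L^2$ sections of $|K_{\mathfrak B_n}|\prod\chi_b$ in degree $d$. We identify degrees modulo the rank by tensoring with a fixed line bundle of degree one, and put $\widetilde{\mathcal H}=\bigoplus_{d\in\mathbb Z/n}\widetilde{\mathcal H}^d$. The compact group $\mathrm{Pic}^0(X)$ acts on $\widetilde{\mathcal H}$ and commutes with the $H_y$. The space $\mathcal H$ is its subspace of invariants.

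### 2.3. Lemmas about opers

Define $\widetilde{\mathrm{Op}}_\chi$ like $\mathrm{Op}_\chi$, but allow a term $a_1\partial^{n-1}$. By (1.2), $a_1$ is a holomorphic 1-form on $X$.

Let $\mathcal Q$ be the space of holomorphic operators $Q:\kappa^{-1}\to K\kappa$ of order less than $n$ on $X^\circ$ with $y^{r(n-1)}Q\in\mathbb C\{y\}[\delta]$ at each $p$. The corresponding sheaf has graded pieces $K\Omega^j$, $0\le j<n$, with $K$ as the top quotient. Since $H^1(K\Omega^j)=0$ for $j>0$, the set $\mathrm{Op}_\chi$ is nonempty. Moreover $\widetilde{\mathrm{Op}}_\chi=L_0+\mathcal Q$ for any $L_0\in\mathrm{Op}_\chi$, and
$$N:=\dim\mathcal Q=\tbinom n2w+n(g-1)+1 .$$
Transposing (1.2) shows that $L\mapsto(-1)^nL^t$ identifies $\widetilde{\mathrm{Op}}_\chi$ with $\widetilde{\mathrm{Op}}_{\chi^{-1}}$.

If $r\ge2$, every direction at $p$ lies in a sector on which $L$ has a basis of solutions
$$u_b=y^{r(n-1)/2}\exp\big(\textstyle\int\gamma_b\big)(1+O(y)),$$
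with asymptotic expansions that may be differentiated [Wa]. If $r=1$, the method of Frobenius gives a basis with these orders of growth, up to logarithms. The dual basis of solutions of $L^t$ is
$$v_b=\pm\mathrm{Wr}(u_1,\dots,\widehat{u_b},\dots,u_n)/\mathrm{Wr}(u_1,\dots,u_n).$$
It has the same growth with $-\gamma_b$ in place of $\gamma_b$.

Let $L,L'\in\widetilde{\mathrm{Op}}_\chi$. A section $\beta$ of $|K|^{1-n}$ on $X^\circ$ is *admissible* for $(L,L')$ if $L\beta=0$, $L'^t\bar\beta=0$, and $y^{-r(n-1)}\beta$ is square-integrable near each $p$. Put
$$W(\beta)=\det(\partial^i\bar\partial^j\beta)_{0\le i,j<n},\qquad\mathfrak h=L^2(X,K\kappa\bar\kappa^{-1}).$$

**Lemma 2.1.** *Let $\beta$ be admissible for $(L,L')$. Then for all $i,j$,*
$$\delta^i\bar\delta^j\beta=O\big(|y|^{r(n-1)}\big|\log|y|\big|^c\big). \tag{2.4}$$
*If $\beta\neq0$, then $W(\beta)$ vanishes nowhere.*

*Proof.* Suppose $r\ge2$. On a sector write $\beta=\sum c_{ab}u_a\bar v_b$, where the $v_b$ belong to $L'$. Elliptic estimates on discs of radius $\varepsilon|y|^r$ show that all $\delta^i\bar\delta^j\beta$ grow at most polynomially. The matrices $(\delta^iu_a/u_a)$ and $(\delta^jv_b/v_b)$ tend to invertible Vandermonde matrices. Hence each term $c_{ab}u_a\bar v_b$ grows at most polynomially.

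So if $a\ne b$ and $c_{ab}\ne0$, the leading term of $\int(\gamma_a-\gamma_b)$ has nonpositive real part on the open sector. That real part is then negative, and the term decays exponentially on smaller sectors. The diagonal terms satisfy (2.4).

Suppose $r=1$. Being single-valued, $\beta$ is a convergent sum of terms $|y|^{n-1}y^\alpha\bar y^{\alpha'}\log^i|y|$, where $\alpha$ and $\alpha'$ both lie in $\operatorname{Res}\gamma_b+\mathbb Z$ for some $b$. Unitarity of $\chi_b$ gives $2\operatorname{Re}\operatorname{Res}\gamma_b\in\mathbb Z$. So $\operatorname{Re}(\alpha+\alpha')$ is an integer, and square-integrability forces it to be nonnegative. This proves (2.4).

Let $m$ be the rank of the matrix $(c_{ab})$, and suppose $0<m<n$. The minor $W_m=\det(\partial^i\bar\partial^j\beta)_{i,j<m}$ is a nonzero section of $|K|^{m(m-n)}$. Locally it is a holomorphic function times an antiholomorphic one. By (2.4) it is $O(|y|^{rm(n-m)})$ up to logarithms. So $|W_m|^{1/m(n-m)}$ is a section of $|\Omega^{-1}|$ whose logarithm, in holomorphic frames, extends subharmonically over $S$. The Poincaré–Lelong formula gives $-w\ge0$, a contradiction. Thus $m=n$, and $W(\beta)$ vanishes nowhere. ∎

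**Lemma 2.2.** *(a) If a nonzero $\beta$ is admissible for $(L,L')$, then $L=L'$.*

*(b) $L$ is real if and only if it has a nonzero admissible $\beta$. This $\beta$ is unique up to a scalar.*

*(c) Fix a basis $Q_1,\dots,Q_N$ of $\mathcal Q$. For real $L$ the vectors*
$$S_L=Q_1\beta\wedge\dots\wedge Q_N\beta\in\Lambda^N\mathfrak h$$
*are nonzero and pairwise orthogonal.*

*Proof.* Let $\beta\neq0$ be admissible. By (2.4), $Q\beta$ grows at most logarithmically for $Q\in\mathcal Q$, so it lies in $\mathfrak h$. The map $Q\mapsto Q\beta$ is injective because $W(\beta)\ne0$.

Let $\beta'$ be another admissible section, with $L'^t\bar\beta'=0$. We claim that
$$\langle L'\beta,Q\beta'\rangle=0\qquad(Q\in\mathcal Q). \tag{2.5}$$
Put $f=\overline{Q\beta'}$. Then $L'^tf=\bar Q\,L'^t\bar\beta'=0$, so integration by parts leaves only integrals over small circles around $S$. Their integrands are bounded multiples of $y^{-r(n-1)}\,\delta^i\beta\,\delta^jf\,d\bar y$. These integrals tend to zero by (2.4).

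(a) Take $\beta'=\beta$ and $Q=L'-L$ in (2.5). Then $\|Q\beta\|^2=0$, so $Q=0$.

(b) The formula $\beta=\sum_b\iota(u_b)\bar v_b$ identifies antilinear endomorphisms $\iota$ of the local system with single-valued solutions of $L\beta=0=L^t\bar\beta$. If $\iota$ preserves the growth filtrations, each term satisfies (2.4), as in the proof of Lemma 2.1. Conversely, (2.4) says that $\iota$ increases the size of $(u,\delta u,\dots,\delta^{n-1}u)$ by at most a power of the logarithm.

By Lemma 2.1 every nonzero admissible $\beta$ has an invertible matrix $(c_{ab})$. A complex vector space of matrices with this property has dimension at most one.

(c) We have shown that $S_L\neq0$. If $L\ne L'$, then by (2.5) the nonzero vector $(L'-L)\beta\in\mathcal Q\beta$ is orthogonal to $\mathcal Q\beta'$. So the determinant $\det\langle Q_i\beta,Q_j\beta'\rangle$ vanishes. ∎

By uniqueness, $\iota^2$ is a scalar. If $D$ is not reduced, then $\iota$ preserves a line, so this scalar is positive. The monodromy and Stokes data of a real oper are therefore defined over $\mathbb R$.

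## 3. Hecke operators

### 3.1. Charts

In this subsection $k\ge2$, and we work on $\mathfrak B_k^{\rm red}$ with degrees taken modulo $k$. A *chart* is a holomorphic family of objects whose Kodaira–Spencer map is everywhere surjective. A measurable half-density $u\ge0$ on the generic locus pulls back to any chart. For a relatively compact subset $C$ of a chart, put $\|u\|_C=\int_Cu$, using any smooth metric and volume form.

The fiber product of two charts over the stack is a manifold that is submersive over both. Hence $\|u\|_{C'}\le c\|u\|_C$ whenever $C'$ is compact and each of its bundles also occurs in the interior of $C$.

Say that $E$ *has a gap* if two consecutive Harder–Narasimhan slopes of the underlying bundle differ by more than $2g-2+|S|$. The bundles without a gap form a bounded family, so they embed in a fixed bundle with bounded colength. Quot schemes and flag varieties are compact. So all these bundles occur in the interior of one compact subset $C_0$ of a possibly disconnected chart. Call a bundle *shallow* if it occurs in the interior of $C_0$.

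**Lemma 3.1.** *For any compact subset $C$ of a chart, $\|u\|_C\le c\|u\|_{C_0}$ for all $u$. For each $\varepsilon>0$ there is a compact set $C'\subset C$ of shallow bundles with $\|u\|_{C\setminus C'}\le\varepsilon\|u\|_{C_0}$ for all $u$.*

*Proof.* Both statements are local on $C$, and they pass from one chart to another through the fiber product. We prove them near a point $E$, by induction on $\dim\operatorname{End}E$. All Hom and Ext groups here respect the flags. If $E$ is shallow, there is nothing to prove.

Otherwise a gap gives $A\subset E$, with quotient $B$, such that $\operatorname{Hom}(A,B)=0$ and $\operatorname{Ext}^1(B,A)=0$. So $E=A\oplus B$. Let $(A_x,B_x)$ be a versal deformation of the pair. The extensions $\xi\in\operatorname{Ext}^1(A_x,B_x)$ then form a chart near $E$, in which $\xi$ has $h(A,B)$ complex coordinates. Scaling one summand gives
$$u(x,t\xi)=|t|^{-a}u(x,\xi),\qquad a=h(A,B)-h(B,A). \tag{3.1}$$
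By (2.1) we have $a<2h(A,B)$. So the integrals of $u$ over dyadic shells in $\xi$ form a convergent geometric series.

For $\xi\ne0$ the identity of $A_x$ does not lift to the extension. The extension therefore has an endomorphism algebra of smaller dimension than $A_x\oplus B_x$, and hence than $E$. So the inductive hypothesis applies to each shell, and both statements follow. ∎

**Lemma 3.2.** *There is a half-density $u_0$, positive almost everywhere, with $\|u_0\|_{C_0}<\infty$.*

*Proof.* We may fix the determinant. Indeed, one can then take the minimum over the finitely many translates by $k$-torsion line bundles, and extend invariantly under $\mathrm{Pic}^0$.

A power $K_{\mathfrak B}^{-j}$ descends to an ample line bundle on the projective moduli space of semistable parabolic bundles [MS, Su]. Let $\theta$ be a general section, with $j$ sufficiently divisible. By Bertini's theorem its divisor is reduced on the semistable locus.

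By (2.1) the unstable locus has codimension at least two, unless $k=2$ and $2g-2+|S|=1$. In that case the general point of an unstable divisor is a sum of line bundles $A\oplus B$ with $h(A,B)=1$ and $\operatorname{Hom}(B,A)=\operatorname{Ext}^1(B,A)=0$. The scaling in (3.1) then shows that $\theta$ vanishes there to order exactly $j$. In all cases $\theta$ extends to the whole stack, and its divisor has multiplicities less than $2j$.

We claim that $u_0=|\theta|^{-1/j}$ is locally integrable on every chart. View the flag at a point $p\in S$ as a periodic chain of lattices. Forgetting one lattice in each period makes the stack a $\mathbb P^1$-bundle, and $\theta$ has degree $2j$ on the fibers. By uniformization at $p$ and connectedness of the affine building, any two points are joined by a chain of such lines. So it suffices to show that integrability near one point of a line implies integrability near the whole line.

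Write $\theta=\sum a_i(x)t^i$ over a chart of the base, and let $d(x)$ be the spherical diameter of the set of roots. The integral of $u_0$ over any fixed disc in $t$ is at least $c\|a(x)\|^{-1/j}$. So $\|a\|^{-1/j}$ is locally integrable. By resolution of singularities it is locally in $L^{1+\varepsilon}$ for some $\varepsilon>0$. On the other hand,
$$\int_{\mathbb P^1}u_0\le c\,\|a(x)\|^{-1/j}\big(1+|\log d(x)|\big).$$
Indeed, at distance greater than $2d$ from the roots the integrand has an inverse square singularity, which gives the logarithm. On the remaining region, rescale by $d$. At each point at most $2j-1$ roots are then close, and Hölder's inequality bounds the integral.

The multiplicities of $\theta$ are less than $2j$, so $\theta$ is not generically a power of a linear form in $t$. A nonzero coefficient $f(x)$ of its Hessian satisfies $|f|\le c\,d$. Hence $\log d$ is locally in every $L^q$ with $q<\infty$, and Hölder's inequality finishes the proof. ∎

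### 3.2. Boundedness

**Proposition 3.3.** *In every rank, the integral $H_y\psi$ converges absolutely almost everywhere for $\psi\in L^2$. It defines a bounded operator, with norm locally bounded in $y$. Every $L^2$ section is locally integrable on every chart. The operators $H_y$ on $\widetilde{\mathcal H}$ are normal and commute.*

*Proof.* In rank one $H_y$ is a translation, so let $k\geq2$. Let $\mathbf H_y$ be the untwisted Hecke operator on $\mathfrak B_k^{\rm red}$. Its adjoint is the integral over lower modifications. The modifications of the bundles in $C_0$ form a compact subset of a chart. So Lemma 3.1 gives
$$\|\mathbf H_yu\|_{C_0}+\|\mathbf H_y^*u\|_{C_0}\le c\|u\|_{C_0},$$
locally uniformly in $y$. Define a half-density $I$ by $\|u\|_{C_0}=\int uI$. Almost everywhere, it is positive by Lemma 3.1 and finite by Lemma 3.2. The inequality says that $\mathbf H_y^*I\le cI$ and $\mathbf H_yI\le cI$. By the Schur test, $\|\mathbf H_y\|\le c$.

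By uniformization at $y$, any bundle is reached from a generic one by a chain of upper and lower modifications. These chains, started in a small ball of the generic locus, form a chart. Boundedness of $\mathbf H_y$ therefore gives $\|u\|_{C_0}\le c\|u\|_{L^2}$. In other words, $I\in L^2$.

For a twisted half-density $\psi$ on $\mathfrak B_k$, let $[\psi]$ be its $L^2$ norm along the fibers of $\mathfrak B_k\to\mathfrak B_k^{\rm red}$. Hecke modifications identify these fibers. So Minkowski's inequality gives $[H_y|\psi|]\le\mathbf H_y[\psi]$. This proves boundedness, and local integrability follows from the Cauchy–Schwarz inequality along the fibers.

Pushing a test density forward along a smooth family of submersions gives a smooth family of test densities. Hence, for $\psi\in L^2$:

$(*)$ The integral of $\psi$ against a test section on a chart depends smoothly on any parameters on which the chart depends holomorphically.

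Take a ball in the generic locus, together with a varying trivialization at $y$. Modifying in a prescribed direction gives a chart that depends holomorphically on $y$ and on the direction. By $(*)$, $\langle H_y\psi,\varphi\rangle$ is smooth in $y$ for every test section $\varphi$. So $H_y$ is weakly continuous.

For $y\ne y'$, the operator $H_y$ commutes with $H_{y'}$ and $H_{y'}^*$, by Fubini's theorem and the locality of the Beilinson–Drinfeld isomorphism. Letting $y'\to y$ gives normality. ∎

### 3.3. Compactness

**Proposition 3.4.** *$H_y$ is compact on each $\mathrm{Pic}^0$-isotypic component of $\widetilde{\mathcal H}$.*

*Proof.* Let $\Gamma\subset\mathrm{PGL}_n(\mathcal O_D)$ consist of the elements that are upper triangular on $S$. Then $\widetilde{\mathcal H}$ is the space of half-densities on $\mathfrak B_n^{\rm red}$ with values in a unitary representation $\pi$ of $\Gamma$. This representation is induced from a character of the upper triangular subgroup.

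Let $e_{ab}$ denote the matrix units. On the Lie algebra of the unipotent radical of $\Gamma$, the character defines an alternating form. For $a<b$ it pairs $e_{ab}z^i$ ($0\le i<r$) with $e_{ba}z^j$ ($0<j<r$) through $\operatorname{Res}z^{i+j}(\gamma_a-\gamma_b)$. By genericity this pairing is nondegenerate in the second variable. So the upper triangular subalgebra is a polarization.

By Kirillov's theory [Ki], $\pi$ is irreducible under the unipotent radical, and integrable functions on that radical act by compact operators. Therefore $\pi(f)$ is compact for every $f\in C_c(\Gamma)$.

Let $\mathsf P$ be an isotypic projector, and put $T=\mathsf P(H_y^*H_y)^m$. It suffices to prove that $T$ is compact for some $m$. The value $T\psi(E)$ is an integral over a connected projective manifold $R_E$. Its points are a chain of $2m$ modifications and a line bundle of degree zero.

Transporting a trivialization of $E|_D$ maps $R_E$ to the stack of bundles with a projective trivialization on $D$. By uniformization, the images for all $m$ cover a component of that stack. By Sard's theorem, the map is a submersion at some point for some $m$. This property is open in $E$. It persists when $m$ grows, since one can append a modification and its inverse. So one $m$ works for all $E\in C_0$.

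Let $\mathfrak L$ be the Banach space with norm $\|[\psi]\|_{C_0}$. We show that $T$ is compact on $\mathfrak L$. The union $R$ of the $R_E$, $E\in C_0$, is a compact subset of a chart, through the final bundle $E'$ of the chain. Let $\Sigma\subset R$ be the closed analytic set where submersivity fails.

Submersivity means that the correspondence is smooth over the product of the two stacks, so it is symmetric in $E$ and $E'$. Hence $\Sigma$ meets the fiber over each shallow $E'$ in a null set. By Dini's theorem and the second part of Lemma 3.1, $\Sigma$ has neighborhoods $O$ with $\|u\|_O\le\varepsilon\|u\|_{C_0}$ for arbitrarily small $\varepsilon$.

Away from $\Sigma$, use a partition of unity and push forward along submersions. This writes the rest of $T$ as a finite sum of operators
$$\psi\mapsto\int k(x,x',h)\,\pi(h)\psi(x')\,dh\,dx'$$
between charts, with $k$ smooth and compactly supported. Their kernels are continuous functions of $(x,x')$ with values in compact operators. So they are compact on $L^1$, and $T$ is compact on $\mathfrak L$.

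By duality, $T$ is compact on $\mathfrak L^*=\{\psi:[\psi]\le cI\text{ for some }c\}$. This is a dense subspace of $\widetilde{\mathcal H}$ with a stronger norm. We conclude as in [Lax]. For each $\varepsilon>0$, $\mathfrak L^*$ has a $T$-invariant subspace of finite codimension on which the spectral radius is less than $\varepsilon$. That subspace lies in the spectral subspace of the self-adjoint operator $T$ for $[-\varepsilon,\varepsilon]$. The latter therefore has finite codimension in $\widetilde{\mathcal H}$. ∎

### 3.4. Spectral decomposition

By the spectral theorem, $\widetilde{\mathcal H}$ has an orthonormal basis of joint eigenvectors. Their eigenvalues $\beta(y)$ are smooth by $(*)$.

**Proposition 3.5.** *There is a real, nowhere vanishing function $c(x)$ on $X^\circ$ such that every joint eigenvector $\psi$, with eigenvalue $\beta$, satisfies*
$$W(\beta)(x)\,\psi(E)=c(x)\,\psi(E(x)).$$
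*In particular $W(\beta)$ vanishes nowhere, and the $H_y$ have zero common kernel.*

*Proof.* Fix a coordinate disc around $x$. Let $\mathsf Q$ be the manifold of lattices $\Lambda\supset\mathcal O^n$ for which $\mathcal T=\Lambda/\mathcal O^n$ has length $n$ and is supported in the disc. It is the quotient by $\mathrm{GL}_n$ of the set of pairs $(A,j)$ of $n\times n$ matrices such that $A$ has spectrum in the disc and $\ker j$ contains no nonzero $A$-invariant subspace. The lattice $\Lambda$ is spanned by $\mathcal O^n$ and the columns of $j(z-A)^{-1}$. Thus $K_{\mathsf Q}=(\det\mathcal T)^n$. Let $y_1,\dots,y_n$ be the eigenvalues of $A$.

Take a test section $\varphi$ supported in a small ball of the generic locus. Let $Z$ parametrize the bundles $E$ in this ball, together with trivializations on the disc that vary by polynomial matrices of degree less than $n$. Lift $\varphi$ to a test section on $Z$.

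For each $\Lambda$, the modified bundles $E_\Lambda$ form a chart over $Z$. Indeed, $H^1(\mathcal End\,E(-\sum y_i))\to H^1(\mathcal End\,E_\Lambda)$ is surjective, where endomorphisms preserve the flags. By $(*)$, $F(\Lambda)=\int_Z\psi(E_\Lambda)\bar\varphi$ is smooth.

Trivialize $\lambda(\det E_\Lambda)/\lambda(\det E)$ by the basis $\prod_{l\le i}(z-y_l)^{-1}$, $1\le i\le n$. By (2.2), $F$ is then a density on $\mathsf Q$.

For distinct $y_i$, apply (2.3) one step at a time. The measure defining $H_{y_1}\cdots H_{y_n}$ is $\prod_{i<l}|y_i-y_l|^2$ times the standard measure on the $n$ directions of modification. This is the measure $dA\,dj/dg$ divided by Lebesgue measure on characteristic polynomials. Choose a cutoff $\eta(A,j)$ with integral one on each $\mathrm{GL}_n$-orbit, and put $f(A)=\int F\eta\,dj$. Then
$$\langle\psi,\varphi\rangle\prod_i\beta(y_i)=c\prod_{i<l}|y_i-y_l|^2\int f\big(g\operatorname{diag}(y)g^{-1}\big)\,dg,$$
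where $g$ runs over $\mathrm{GL}_n$ modulo the diagonal torus. Since $\mathsf Q$ is proper over the space of characteristic polynomials, we may take $f$ smooth and compactly supported for $y$ near $(x,\dots,x)$.

Apply $\prod_{i<l}(\partial_i-\partial_l)(\bar\partial_i-\bar\partial_l)$ and let all $y_i$ tend to $x$. The left side gives $n!\,W(\beta)(x)\langle\psi,\varphi\rangle$. Harish-Chandra's limit formula for a complex reductive Lie algebra [HC] states that the right side gives a nonzero real constant times $f(x\cdot1)$. The only lattice with $A=x\cdot1$ is $\mathcal O(x)^n$. So $f(x\cdot1)$ is a positive multiple of the pairing of $\psi(E(x))$ with $\varphi$. ∎

This proves Theorem 1.1(a).

## 4. Separation of variables

### 4.1. Bundles with a section

For $E\in\mathfrak B_k$, with $1\le k\le n$, put
$$J=\det E\otimes\Omega^{-k(k-1)/2},\qquad V=H^0(E\otimes\Omega^{1-k}),\qquad\lambda_j=\lambda(E\otimes\Omega^{1-j}).$$
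Let $\mathfrak B_k^m$ be the component where $\deg J=m$. We only use $m=N$ and $m=N+1$. The Euler characteristic of $E\otimes\Omega^{1-k}$ is
$$v=m-N+1+\sum_{j=k}^{n-1}(jw+g-1)\ge1.$$
Let $\widetilde F_b\subset E$ be the preimage of $F_b$. Thus $\widetilde F_0=E(-D)$ and $\widetilde F_k=E$.

By considering direct sums of general line bundles, we may assume the following on the generic locus.

- **(G1)** $H^1(E\otimes\Omega^{1-k})=0$. So $\dim V=v$ and $\det V=\lambda_k$.
- **(G2)** If $k<n$ and $m=N+1$, then $V$ generates $E\otimes\Omega^{1-k}$. Indeed, $v>2k$ in this case.
- **(G3)** $H^1(\widetilde F_b\otimes\Omega^{1-b})=0$ for $1\le b<k$. Indeed, $\widetilde F_b$ is a general bundle, and the Euler characteristic is $v+(k-b)(kw-\deg D)\ge0$.

For $k\ge2$, consider the stack of pairs $(E,s)$, where $s:\Omega^{k-1}\to E$ is a subbundle transversal to $F_{k-1}$. The quotient $E'$ lies in $\mathfrak B_{k-1}^m$, and $F_{k-1}$ splits the extension over $D$. Write $V'=V(E')$. Such a pair is the same as $E'$ together with an extension
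$$\xi\in\operatorname{Ext}^1(E',\Omega^{k-1}(-D))=V'^*.$$

A general section of a general $E$ is of this kind. Indeed, the pairs for which $s$ has $t$ zeros form a stack of dimension smaller by $t(k-1)$. So the projective bundle $\mathbb P(V)$ over the generic locus of $\mathfrak B_k^m$ and the projective bundle $\mathbb P(V'^*)$ over that of $\mathfrak B_{k-1}^m$ have a common dense open subset $Y_k$.

For $k=1$, let $Y_1\subset\mathbb P(V)$ be the set where $s$ has distinct zeros, all in $X^\circ$.

Define line bundles on $\mathfrak B_k$ by
$$\mathcal A_k=\lambda(J\kappa^{-1})^{-1}\prod_{j<k}\lambda_j,\qquad\mathcal B_k=\lambda\big(J\kappa((n-1)D)\big)^{-1}\lambda_1\prod_{j<k}\lambda_j,$$
$$\mathcal M_k=\mathcal A_k\,\overline{\mathcal B_k}\,\prod_{b\le k}\chi_b\,|\nu_b|^{n+1-2b}.$$
They have three properties.

- **(M1)** $|\mathcal M_k\lambda_k|=|K_{\mathfrak B_k}|$, and $\mathcal M_n\lambda_n=|K_{\mathfrak B_n}|\prod\chi_b$.
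- **(M2)** On pairs $(E,s)$ as above, $\mathcal M_k(E)=\mathcal M_{k-1}(E')\,|\lambda_{k-1}|^2$.
- **(M3)** For a modification at any $y\in X$, we have $\mathcal A_k(E)\,\ell=\mathcal A_k(E^-)\,\omega\,\kappa((k-1)D)_y$. For $y\in X^\circ$ we also have $\mathcal B_k(E)=\mathcal B_k(E^-)\,\omega\,\kappa_y^{-1}$.

Property (M1) follows from (2.2), because
$$\mathcal A_k\lambda_k=\Theta\langle\det E,\kappa\rangle,\qquad\mathcal B_k=\Theta\langle\det E,\kappa\Omega^{k-n}\rangle .$$
For (M2), note that $E$ and $E'$ have the same $J$, and the same $\lambda_j$ up to constant lines. Also $s$ trivializes $F_k/F_{k-1}$, once we fix a trivialization of $\Omega|_D$. Property (M3) follows from (2.3). For $k=n$ it induces, up to a constant, the isomorphism that defines $H_y$.

By (M1), $|\mathcal M_k|$ is the bundle of half-densities on $\mathbb P(V)$. Let $\mathcal H_k^m$ be the space of $L^2$ sections of $\mathcal M_k$ there. Its elements are functions of $(E,s)$ with values in $\mathcal M_k(E)$, invariant under isomorphisms.

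**Proposition 4.1.** *Fourier transform along $V'^*$ gives a scalar multiple of a unitary map $\mathcal F:\mathcal H_k^m\to\mathcal H_{k-1}^m$. Also $\mathcal H_1^m=\Lambda^m\mathfrak h$.*

*Proof.* By (M2), an element of $\mathcal H_k^m$ is a density along $V'^*$ with values in $\mathcal M_{k-1}$. Its absolute value is a half-density in two ways, by (M1) for $k$ and for $k-1$. The two identifications differ by the absolute value of an invertible regular function on the stack of pairs. That function is constant, since every extension degenerates to the split one and $\mathfrak B_{k-1}^m$ has only constant functions.

So on each fiber $V'^*\cong\mathbb C^{v'}$ we have a function homogeneous under $|t|^{-v'}$ times a unitary character. Its norm is the $L^2$ norm on the sphere. Fourier transform is unitary on such functions, by Bochner's formula for spherical harmonics.

Now let $k=1$, and let $s$ have zeros $x_i$. Then $E_{x_i}=K_{x_i}^{-1}$, and $\lambda(E\otimes\mathcal N)$ is the exterior product of the lines $(K^{-1}\mathcal N)_{x_i}$. So sections of $\mathcal M_1$ are antisymmetric sections of $\boxtimes\,K\kappa\bar\kappa^{-1}$.

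The two norms differ by the absolute value of an invertible function, which extends to the compact space $\mathrm{Sym}^mX$. Indeed, the trivializations of $\nu_1$ and of $\bigotimes\mathcal O(D)_{x_i}$ used here vanish on the same divisor, and they enter with opposite exponents. So the function is constant. ∎

Let $U_k:\mathcal H_k^m\to\Lambda^m\mathfrak h$ be the composite. On $\mathfrak B_n^N$, which has degree $d_0=N+\binom n2w$, the space $V$ is the line spanned by $s$. By (M1), we obtain a scalar multiple of a unitary map
$$U:\widetilde{\mathcal H}^{d_0}\to\Lambda^N\mathfrak h,\qquad U\psi=U_n(s^{-1}\psi).$$

### 4.2. Hecke operators with a vector index

Let $\sigma$ be a section of $E_y\otimes\mathcal M_k$ on $\mathbb P(V)$, over $\mathfrak B_k^{N+1}$. For $E^-\in\mathfrak B_k^N$ and $s\in V(E^-)$ put
$$(\mathbf a_y\sigma)(E^-,s)=\int_{E\supset E^-}\big(\sigma(E,s)\bmod E^-\big).$$
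By (M3) this is a section of $\mathcal M_k\,\kappa_y\bar\kappa_y^{-1}$. For $k\ge2$ it depends only on the image of $\sigma$ in $E'_y$.

**Lemma 4.2.** *Let $\sigma$ be bounded. In each of the following cases, $\int|\sigma\bmod E^-|$ is square-integrable in $(E^-,s)$, with norm locally bounded in $y$.*

*(i) The support of $\sigma$ lies over a compact subset of the generic locus, and either $k<n$, or $\sigma$ comes from a bounded section of $V\otimes\mathcal M_n$.*

*(ii) $k\ge2$, and $\sigma$ has compact support in $Y_k$. Here the integrand may be any bounded $\ell\mathcal M_k$-valued function of $(E^-\subset E,s)$ with such support.*

*Proof.* (i) Use the exact sequence $0\to V(E^-)\to V(E)\to\ell\,\Omega^{1-k}\to0$. The norm of $\sigma\bmod E^-$ is at most a constant times the norm of the map $V(E)\to\ell\,\Omega^{1-k}$. For $k<n$ this follows from (G2), and for $k=n$ from the hypothesis. So the $L^2$ norm of $\sigma\bmod E^-$ along $\mathbb P(V(E^-))$ is dominated by a bounded, compactly supported half-density in $E$. Now apply Minkowski's inequality and Proposition 3.3.

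(ii) Apart from one point, the Hecke fiber consists of pairs $(E',\xi)$. Here $E'\supset E'^-$ is a modification, and $\xi\in V'^*$ restricts to the given $\xi^-\in V(E'^-)^*$. By (M2) and (M3), the integral is the translation-invariant integral over the affine line of such $\xi$, followed by the integral over $E'$ in rank $k-1$.

Scalars act on $\ell$ with weight one, so the integrand is $O(|\xi|^{-v'-1})$, where $v'=\dim V'\geq2$. By (G2) for $E'$, its integral over the line is uniformly $O(|\xi^-|^{1-v'})$. This has bounded $L^2$ norm on $\mathbb P(V(E'^-)^*)$. Apply Minkowski's inequality and Proposition 3.3 in rank $k-1$. ∎

**Lemma 4.3.** *Let $\sigma$ be a smooth section of $E'_y\otimes\mathcal M_k$ with compact support in $Y_k$. Then $\mathcal F\sigma$ is smooth on $\mathbb P(V')$, and $\mathcal F\mathbf a_y\sigma=c\,\mathbf a_y\mathcal F\sigma$.*

*Proof.* On each fiber, write $\sigma$ as an integral of dilates of a test function on $V'^*\setminus0$. Smoothness follows. For a test function, Fourier transform turns integration along $V'^*\to V(E'^-)^*$ into restriction to $V(E'^-)\subset V'$. Integrate this identity over the dilates and then over $E'$, using the description and the bounds in the proof of Lemma 4.2(ii). ∎

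## 5. The differential equation

For $F(y;x_1,\dots,x_N)$ antisymmetric in the $x_i$, put
$$\operatorname{Alt}F=\sum_{i=0}^N(-1)^iF(x_i;x_0,\dots,\widehat{x_i},\dots,x_N).$$
The rest of Theorem 1.1 will follow from one identity.

**Proposition 5.1.** *For all $\psi\in\widetilde{\mathcal H}^{d_0+1}$ and $Q\in\mathcal Q+\mathbb CL_0$,*
$$\operatorname{Alt}\big(Q_y\,UH_y\psi\big)=0$$
*as a distribution on $(X^\circ)^{N+1}$.*

We prove it by trading one derivative in $y$ for one Fourier transform at a time, until only the residue theorem remains. Throughout, $m=N+1$, and $\kappa$ is trivialized by the local coordinate.

### 5.1. Differentiating the Hecke integral

A *field* is a smooth section $\sigma$ of $E_y\otimes\mathcal M_k$ on $Y_k$ that depends holomorphically on $y$. Near $p\in S$ put
$$\vartheta_b=y^r\gamma_b-\tfrac{r(n-1)}2\,y^{r-1}.$$

The tangent space of $Y_k$ is $H^1$ of the sheaf of endomorphisms of $E$ that kill $s$ and preserve the flag. By Serre duality, the holomorphic differential of a function $h$ on $Y_k$ is therefore a meromorphic map $\Phi_h:E\to E'\otimes K$.

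The operator in the next lemma is a global form of the operator $\partial_y-L(y)$ of the Gaudin model [CT]. Part (a) extends the integration by parts in [KW, §4].

**Lemma 5.2.** *For $k\ge2$ there is a first order holomorphic differential operator $\nabla$, from $E$-valued fields to $E'$-valued fields, that transforms like a connection on $E\otimes\kappa^{-1}$. It has the following properties.*

*(a) $\partial_y\mathbf a_y\sigma=\mathbf a_y\nabla\sigma$ if $\sigma$ has compact support in $Y_k$.*

*(b) $\nabla(h\sigma)=h\nabla\sigma+(\partial_yh)\sigma\pm\Phi_h\sigma$ for a function $h$.*

*(c) Near $p$, the operator $y^r\nabla-\vartheta_b$ maps $\widetilde F_b(E)$-valued fields to $\widetilde F_{b-1}(E')$-valued fields, for $1\le b\le k$.*

*Proof.* Fix $(E^-,s)$, and let $\mathcal P$ be the $k$-dimensional variety of all pairs $(y,E\supset E^-)$. Its tangent space is $\operatorname{Hom}(\ell,E(y)_y)$, and its canonical bundle is $\omega K_y$. By (M3), over $X^\circ$,
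$$T_{\mathcal P}\otimes K_{\mathcal P}=E_y\,\kappa_y^{-1}\,\mathcal A_k(E)\,\mathcal A_k(E^-)^{-1}.$$
The other factors of $\mathcal M_k$ are constant or antiholomorphic along $\mathcal P$. So $\sigma$ defines a $(k-1,0)$-form $\alpha$ with values in an antiholomorphic line bundle. Its restriction to the fiber over $y$ is the integrand of $\mathbf a_y\sigma$. Write $\partial\alpha=dy\wedge\alpha'$, so that $\alpha'$ is a section of $\ell\mathcal M_k$.

Now fix $(y,E,s)$ and vary $E^-$. Then $\ell$ runs over the one-dimensional quotients of $E'_y$. The value $\alpha'$ comes from the 1-jet of $\sigma$ by a holomorphic operation. So it is a holomorphic section of $\mathcal O(1)$, that is, a vector in $E'_y\otimes\mathcal M_k$. This vector is $\nabla\sigma$.

(a) We need Stokes' formula for $f\alpha\wedge d\bar y$, with $f(y)$ a test function, on the open part of $\mathcal P$ where $(E,s)\in Y_k$. This form is a finite sum of contractions $\iota_\zeta\mu$. Here $\zeta$ is a real vector field along the varieties $\mathcal P$, and $\mu$ is a density along them. Both are compactly supported on the manifold of all $(y,E,s,\ell)$.

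The flow of $\zeta$ is complete and preserves $(E^-,s)$. By Lemma 4.2(ii), both $\mu$ and $\mathrm{Lie}_\zeta\mu$ are integrable on almost every $\mathcal P$. Hence $\int\mathrm{Lie}_\zeta\mu=0$.

(b) Take a chart for pairs $(E,s)$ without flags, and local frames of $E$ whose last vector is $s$. Let $\ell$ be given by the $b$-th coordinate, $b<k$. The tangent vector of $\mathcal P$ attached to the $a$-th frame vector replaces $E$ by $(1+\varepsilon e_{ab}/(z-y))E$. It moves $y$ by $\varepsilon$ if $a=b$, and fixes $y$ otherwise. The form $\partial\alpha$ is the divergence of the combination of these vectors with coefficients $\sigma^a$. This gives (b).

(c) Near $p$, describe the flag and its generators by a matrix $g\in\mathrm{GL}_k(\mathbb C[z]/z^r)$. The deformation above multiplies $g$ on the left by $1+\varepsilon\sum_{j<r}y^{-j-1}e_{ab}z^j$, up to terms holomorphic at $y=0$. The rest of the construction extends over $y=0$, once we include the twist by $(k-1)D$ in (M3). So
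$$(\nabla\sigma)^b=\Big(\partial_y-\frac{r(k-1)}y\Big)\sigma^b+\sum_{a}\sum_{j<r}y^{-j-1}\,\mathsf L(e_{ab}z^j)\,\sigma^a+\cdots .$$
Here $\mathsf L$ is the holomorphic derivative along left multiplication. The dots denote a differential operator holomorphic at $y=0$. Thus $y^r\nabla$ is regular at $p$, which is (c) for $b=k$.

Let $\sigma$ take values in $\widetilde F_b$, and let $b\le i<k$. We compute $y^r(\nabla\sigma)^i$ modulo $y^r$. We may choose the frame so that $g=1$ at the point considered.

- For $a<i$, the matrix $e_{ai}z^j$ is strictly upper triangular and acts by zero.
- For $a=i$, the equivariance of $\chi_i|\nu_i|^{n+1-2i}$ gives $\big(y^r\gamma_i-\frac{n+1-2i}2\,ry^{r-1}\big)\sigma^i$.
- For $a>i$, write $\sigma=g\tilde\sigma$, where $\tilde\sigma^a\equiv0$ for all $g$. Then $\mathsf L(e_{ai}z^j)\sigma^a\equiv y^j\sigma^i$. These terms give $(k-i)\,ry^{r-1}\sigma^i$ in total.

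Since $-(k-1)-\frac{n+1-2i}2+(k-i)=-\frac{n-1}2$, we get $y^r(\nabla\sigma)^i\equiv\vartheta_i\sigma^i$. This proves (c). ∎

We need a variant of this construction. Write $s\equiv\rho f_k$ modulo $F_{k-1}$, with $\rho\in\mathcal O_D^\times$. Let $\chi'$ be a smooth character of $\mathcal O_D^\times$, not necessarily unitary, and define $\gamma'$ from it as in §1.2. Call a local field *special* if it has the form $\chi'(\rho)\sigma^\flat$, where $\sigma^\flat$ does not depend on $s$.

Here $\sigma^\flat$ lives on $\mathfrak B_k$, with $\chi_k$ replaced by $\chi_k\chi'$. Special fields with any prescribed value at a point exist as soon as scalar automorphisms act trivially on $\sigma^\flat$. This condition fixes the restriction of $\chi'$ to $\mathbb C^\times$ and nothing more.

Since $\rho$ is constant along $\mathcal P$, we can apply the construction to $\sigma^\flat$ and let $\ell$ run over all quotients of $E_y$. So on special fields $\nabla$ lifts to an $E$-valued operator $\widetilde\nabla$. The computation above, with $i=k$, gives
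$$(y^r\widetilde\nabla-\vartheta_k)\sigma\equiv y^r\gamma'\sigma\mod\widetilde F_{k-1}. \tag{5.1}$$
The operator $\widetilde\nabla$ also exists for $k=1$, where it satisfies (a) pointwise.

For a section $\sigma$ of $V\otimes\mathcal M_k$, let $\operatorname{div}\sigma=\sum\partial\sigma^i/\partial s^i$ be its holomorphic divergence along $V$. Let $[\sigma/s]\in\mathcal O_D$ be the ratio of $\sigma$ and $s$ in $F_k/F_{k-1}$. If $\sigma$ is special, then
$$\operatorname{div}\sigma=\operatorname{Res}_D\big(\gamma'\,[\sigma/s]\,dy\big). \tag{5.2}$$

### 5.2. The residue identity

Let $\mathcal D^{\le j}$ be the sheaf of holomorphic operators $\kappa\to K\kappa$ of order at most $j$. Near $p$ put
$$P_b=y^{-r}(\delta-\vartheta_1)\cdots(\delta-\vartheta_b).$$
Define two sheaves on $X$. Over $X^\circ$ they are
$$\mathcal S(E)=\mathcal D^{\le k}\otimes_{\mathcal O}E,\qquad\mathcal S'(E)=\mathcal D^{\le k-1}\otimes_{\mathcal O}K^{-1}\otimes E.$$
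Near $p$ they are
$$\mathcal S=\bigoplus_{b=0}^kP_b\otimes\widetilde F_b,\qquad\mathcal S'=\bigoplus_{b=1}^kP_{b-1}\otimes\delta\otimes\widetilde F_b .$$
Both are filtered by order, with graded pieces $\widetilde F_b\otimes\Omega^{1-b}$. So a global section $G$ of either has a principal symbol $\sigma(G)\in V$.

For a section $G$ of $H^0(\mathcal S)\otimes\mathcal M_k$, written locally as $\sum Q_i\otimes\sigma_i$, put $\mathbf aG=\sum Q_i(\mathbf a_y\sigma_i)$. This is a well-defined distribution in $y$.

**Lemma 5.3.** *There are constants $c_k$ such that*
$$\operatorname{Alt}(U_k\,\mathbf aG)=c_k\,U_k\big(\operatorname{div}\sigma(G)\big) \tag{5.3}$$
*for smooth $G$ in each of the following cases.*

*(i) $G$ has compact support in $Y_k$.*

*(ii) $G$ has compact support in $\mathbb P(V)$, and either $k<n$, or $G=Q\otimes\sigma$ with $Q\in\mathcal Q+\mathbb CL_0$ and $\sigma$ a smooth section of $V\otimes\mathcal M_n$.*

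In (ii), $Q\otimes\sigma$ is indeed a section of $\mathcal S$. This is because (1.2) gives $L_0\circ y^{r(n-1)}\equiv P_n$ modulo $\mathbb C\{y\}[\delta]$.

*Proof.* We use induction on $k$.

*Step 1: (i) implies (ii).* A proper analytic subset has zero capacity. So there are smooth functions $0\le\eta_j\le1$, vanishing near $\mathbb P(V)\setminus Y_k$, such that $\eta_j\to1$ almost everywhere and $d\eta_j\to0$ in $L^2$ on the support of $G$. Apply (i) to $\eta_jG$. The right side of (5.3) converges in $L^2$. The left side converges as a distribution, by Lemma 4.2(i) and dominated convergence.

*Step 2: lowering the order.* By (G3), the symbol map $H^0(\mathcal S')\to V$ is surjective. Fix a holomorphic splitting on the generic locus of $\mathfrak B_k$, and let $G'$ be the resulting lift of $\sigma=\sigma(G)$. Write $G'$ locally as $\sum P\otimes\zeta\otimes\tau$, with $\zeta$ a vector field. Put
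$$dG'=\sum\big(P\zeta\otimes\tau-P\otimes\nabla_\zeta\tau\big),\qquad G_1=G-dG',$$
with values taken in $E'$. This is well defined by the Leibniz rule. Near $p$,
$$dG'=\sum_b\big(P_b\otimes\tau_b-P_{b-1}\otimes(y^r\nabla-\vartheta_b)\tau_b\big).$$
For $k\ge2$, Lemma 5.2 shows that $G_1$ is a section of $H^0(\mathcal S(E'))\otimes\mathcal M_k$ and that $\mathbf aG=\mathbf aG_1$. Let $\sigma_1\in V'$ be its symbol.

If $G$ is special, we can use $\widetilde\nabla$ instead, for any $k\geq1$. The symbol of order $k-1$ is then a section $\tilde\sigma_1\in H^0(E\otimes\Omega^{2-k})$. By (5.1),
$$\tilde\sigma_1\equiv\gamma'\sigma\,dy\mod\widetilde F_{k-1}\otimes\Omega^{2-k}. \tag{5.4}$$

*Step 3: the case $k=1$.* Here $\mathbf a_y\tau$ is the residue of $\tau/s$ at the zero $y$ of $s$. So $\Lambda(G)=\operatorname{Alt}\mathbf aG$ is a first order holomorphic differential operator on $Y_1$.

Moving $s$ in the direction $\sigma$ moves the zero $x_i$ by $-\operatorname{Res}_{x_i}(\sigma/s)$. Hence $\Lambda$ has the same principal symbol as $-\operatorname{div}\sigma$. For special $G$, the residue theorem together with (5.4) and (5.2) gives
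$$\Lambda(G)=\sum_i\operatorname{Res}_{x_i}(\tilde\sigma_1/s)=-\operatorname{Res}_D(\tilde\sigma_1/s)=-\operatorname{div}\sigma .$$
Special sections span each fiber, so (5.3) holds with $c_1=-1$.

*Step 4: for $k\ge2$ we have $\langle\xi,\sigma_1\rangle=\pm\operatorname{div}\sigma$.* The left side is again a first order holomorphic operator $\Lambda(G)$. By Lemma 5.2(b),
$$\Lambda(hG)-h\Lambda(G)=\pm\langle\xi,\Phi_h\sigma\rangle .$$

The class $\xi$ is represented by the cocycle $R_i-R_j$, where the $R_i:E\to\Omega^{k-1}$ are local retractions of $s$ that kill $F_{k-1}$. The deformation $s+\varepsilon\sigma$ is locally induced by the flag-preserving endomorphisms $\sigma R_i$. So its class is $\sigma(R_i-R_j)$, and the derivative of $h$ along it is $\pm\langle\xi,\Phi_h\sigma\rangle$. Thus $\Lambda-\epsilon\operatorname{div}\sigma$ has order zero, for some sign $\epsilon$.

If $G$ is special, then $\xi\sigma_1$ is the coboundary of the local sections $R_i\tilde\sigma_1$ of $K(D)$. By (5.4) and (5.2), $\Lambda(G)=\epsilon'\operatorname{div}\sigma$, for a sign $\epsilon'$ independent of $\chi'$.

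It follows that $(\epsilon'-\epsilon)\operatorname{Res}_D(\gamma'[\sigma/s]\,dy)$ does not change when $\chi'$ is multiplied by a character trivial on $\mathbb C^\times$. For general $E$ the map $V\to E_p$ has rank at least two. Since $\deg D\ge2$ and the flag is general, some $[\sigma/s]\in\mathcal O_D$ is not a constant. Hence $\epsilon=\epsilon'$. The operator of order zero then vanishes on special sections, so it vanishes.

*Step 5: the inductive step.* By Lemma 4.3, $\mathcal FG_1$ falls under case (ii) in rank $k-1$. Fourier transform turns $\langle\xi,\sigma_1\rangle$ into a constant multiple of $\operatorname{div}\mathcal F\sigma_1$. Writing $\sim$ for equality up to a fixed constant, we get
$$\operatorname{Alt}(U_k\mathbf aG)\sim\operatorname{Alt}(U_{k-1}\mathbf a\mathcal FG_1)\sim U_{k-1}(\operatorname{div}\mathcal F\sigma_1)\sim U_k\langle\xi,\sigma_1\rangle\sim U_k(\operatorname{div}\sigma).$$
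This proves (i) in rank $k$. ∎

*Proof of Proposition 5.1.* By Proposition 3.3 we may assume that $\psi$ is smooth, with compact support in the generic locus of $\mathfrak B_n^{N+1}$. There $\dim V=2$, so $V\otimes\lambda_n^{-1}=V^*$. Choose a smooth Hermitian metric on $V$, up to scale. By (M1),
$$\sigma=\psi\cdot\partial\log\|s\|^2$$
is a smooth section of $V\otimes\mathcal M_n$, where $\partial$ is taken along $V$. Its divergence is zero, because $\partial^2=0$.

Reducing $\sigma$ modulo $E^-$ amounts to restricting this covector to $V(E^-)=\mathbb Cs$. The result is $s^{-1}\psi$. So $\mathbf a_y\sigma=c\,s^{-1}H_y\psi$ with $c\neq0$. Now apply Lemma 5.3(ii) to $Q\otimes\sigma$. ∎

### 5.3. The spectrum

*Proof of Theorem 1.1(b)–(d).* Let $\psi=(\psi^d)\in\widetilde{\mathcal H}$ be a joint eigenvector with eigenvalue $\beta$. We have $H_y\psi^{d+1}=\beta(y)\psi^d$, and $\beta\ne0$ by Proposition 3.5. So each component determines the others, and all are nonzero.

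Put $\Psi=U\psi^{d_0}$. Proposition 5.1 says that
$$Q\beta\wedge\Psi=0\qquad(Q\in\mathcal Q+\mathbb CL_0).$$
Since $W(\beta)\ne0$, the $N$ sections $Q_j\beta$ are linearly independent. A nonzero alternating $N$-form divisible by $N$ independent linear forms is a multiple of their product. Its linear divisors are exactly their span. Hence
$$\Psi=c\,Q_1\beta\wedge\dots\wedge Q_N\beta,\qquad L_0\beta\in\mathcal Q\beta .$$
So $L\beta=0$ for a unique $L\in\widetilde{\mathrm{Op}}_\chi$. The same argument applied to $\bar\psi$ and $\chi^{-1}$ gives $L'\in\widetilde{\mathrm{Op}}_\chi$ with $L'^t\bar\beta=0$.

Contracting $\Psi\in\Lambda^N\mathfrak h$ with suitable test functions shows that $\mathcal Q\beta\subset\mathfrak h$. The operators of order zero in $\mathcal Q$ form $H^0(K\Omega^{n-1})$, which has no base points because $w\ge2$. So $\beta$ is admissible. By Lemma 2.2, $L=L'$ is real and $\Psi$ is proportional to $S_L$.

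The vectors $\Psi$ obtained in this way span a dense subspace of $\Lambda^N\mathfrak h$. If a real oper $L$ did not occur, then $S_L$ would be a nonzero vector orthogonal to all of them, by Lemma 2.2(c). So every real oper occurs.

The eigenvalue $\beta$ determines $\Psi$ up to a scalar, and hence determines $\psi$ up to a scalar. So the joint spectrum is simple.

The oper $L$ determines $\beta$ and $\psi^{d_0}$ up to scalars, and hence each $\psi^d$ up to a scalar. So the eigenvectors with a given $L$ span a space of dimension at most $n$. This space contains the eigenvectors $(\zeta^d\psi^d)_d$ for $\zeta^n=1$, which have the $n$ distinct eigenvalues $\zeta\beta$. Thus exactly $n$ eigenvalues belong to $L$.

It remains to single out $\mathcal H$. If $L=\partial^n+a_1\partial^{n-1}+\cdots$, Liouville's formula gives
$$\partial W(\beta)=-a_1W(\beta),\qquad\bar\partial W(\beta)=\bar a_1W(\beta).$$
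So $|W(\beta)|$ is constant, and $W(\beta)$ is constant exactly when $a_1=0$. Tensoring with $\mathcal O(x)$ is unitary, so the function $c(x)$ of Proposition 3.5 is a constant $c$.

By the same proposition, $W(\beta)$ is constant exactly when $\psi$ is $\mathrm{Pic}^0$-invariant, and then $W(\beta)=c$. So $\psi\in\mathcal H$ if and only if $L\in\mathrm{Op}_\chi$. Finally, $W(t\beta)=t^nW(\beta)$. Hence the $n$ eigenvalues belonging to $L$ are all the admissible solutions with $W(\beta)=c$. ∎

The proof also gives a statement about differential equations alone.

**Corollary 5.4.** *As $L$ runs over the real opers in $\widetilde{\mathrm{Op}}_\chi$, the Slater determinants $\det\big(Q_j\beta(x_i)\big)_{i,j=1}^N$ form an orthogonal basis of $\Lambda^N\mathfrak h$.*
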